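\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\sT}{\mathsf T}
\newcommand{\ep}{\epsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Defect measure and grazing limit]{The defect measure and the grazing limit for large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For general large data, the known global solutions of the inhomogeneous Landau equation, and of the non-cutoff Boltzmann equation with soft potentials, are only supersolutions: the equation for $F/(1+\delta F)$ contains an unknown source $\mu_\delta\ge0$. We construct solutions for which $\int_0^\infty\|\mu_\delta\|\dd\delta/\delta$ is bounded by the loss of entropy and $\|\mu_\delta\|\to0$ as $\delta\to0$. These solutions therefore satisfy the kinetic equation as an equality, with the collision operator taken as a principal value. The result covers all inverse power laws and the Landau equation with $-3\le\gamma<0$, and it survives the grazing limit $s\to1^-$, including the Coulomb case. As an application, the defect measure vanishes identically for a generic angular kernel with a singularity of prescribed order, when the datum has some fractional regularity.
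\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\noindent{\sl AMS Subject Classification (2020):} 35Q20, 35D30, 82C40.

\section{Introduction}

The Landau equation describes the limit of the Boltzmann equation in which all collisions become grazing, cf.\ \cite{Des,AV2}. Both equations have global smooth solutions near equilibrium \cite{Guo,GrS} and in the spatially homogeneous case \cite{GS,ISV}. Yang and Zhou \cite{YZ} proved that, near equilibrium, the limit can be taken directly in the singularity parameter $s$ of the non-cutoff kernel. For large inhomogeneous data, the available theory is that of renormalized solutions. It was created by DiPerna and Lions \cite{DL1,DL2} for cutoff kernels, and extended by Villani \cite{Vil} and Alexandre--Villani \cite{AV1,AV2} to the Landau equation, to non-cutoff kernels and to the grazing limit. In these extensions the equation is replaced by an inequality.

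The purpose of this paper is to recover an equality. We show that the gap in the inequality is a loss of entropy and never a source of particles, so that it disappears when the renormalization is removed.

\subsection{A natural renormalization}
We study the Cauchy problem
\begin{equation}\label{eq}
\sT F:=\partial_tF+v\cdot\nabla_xF=Q(F,F),\quad t>0,\ x\in\TT^3,\ v\in\R^3,\qquad F|_{t=0}=F_0,
\end{equation}
under the sole assumption
\begin{equation}\label{data}
F_0\ge0,\qquad \int F_0(1+|v|^2+|\log F_0|)\dd x\dd v<\infty .
\end{equation}
Write $z=v-v_*$. The operator $Q$ is either the Boltzmann operator
\[
Q(F,F)=\int B\,(F'F'_*-FF_*)\dd\sigma\dd v_*,\qquad B=|z|^\gamma b(\theta),\quad \cos\theta=\frac{z}{|z|}\cdot\sigma,
\]
with $b\ge0$ supported in $[0,\pi/2]$ and $v',v'_*=\frac{v+v_*}2\pm\frac{|z|}2\sigma$, or the Landau operator
\[
Q(F,F)=\nabla_v\cdot\int a(z)\big(F_*\nabla F-F(\nabla F)_*\big)\dd v_*,\qquad a=\Lambda|z|^{\gamma+2}\Pi(z),\quad \Pi(z)=I_3-\frac{z\otimes z}{|z|^2},
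\]
with $\Lambda>0$.

We treat the two together. Set $\ep=\sin\frac\theta2\in I:=[0,2^{-1/2}]$ and $c=\cos\frac\theta2$. In the Boltzmann case let $m$ be the image of $\ep^2b\dd\sigma$ on $I$. In the Landau case let $m=4\Lambda\delta_0$. In both cases we call the pair $(\gamma,m)$ the kernel and denote it by $B$. It is \emph{admissible} if $-3\le\gamma\le2$ and, for some $0\le q<2$,
\begin{equation}\label{adm}
[B]:=\sup_{r\ge1}\ r^{\gamma-q}\int\min\{r^2,\ep^{-2}\}\dd m<\infty .
\end{equation}
It is \emph{singular} if $\int\ep^{-2}\dd m=\infty$. The scaled kernel of \cite{YZ} is
\begin{equation}\label{bs}
B^{s,\gamma}=|z|^\gamma b^s(\theta),\qquad b^s=(1-s)\ep^{-2-2s}1_{\theta\le\pi/2},\qquad 0<s<1.
\end{equation}
For this kernel $\dd m=8\pi(1-s)\ep^{1-2s}\dd\ep$, so that
\begin{equation}\label{ms}
\int\min\{r^2,\ep^{-2}\}\dd m\le4\pi s^{-1}r^{2s},\qquad m\rightharpoonup4\pi\delta_0\quad\text{as }s\to1^-.
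\end{equation}
Thus $B^{s,\gamma}$ is admissible and singular for $-3\le\gamma<2-2s$. So are the exact kernels of the potentials $r^{-1/s}$, for which $\gamma=1-4s$, and the Landau kernels with $-3\le\gamma<0$.

The bounds \eqref{data} do not define $Q(F,F)$ as a distribution, so one considers $\beta'(F)Q(F,F)$ for concave $\beta$. We parametrize $\beta$ by the weight $w(k)=-k\beta''(k)$, because the entropy $-k\log k$ then corresponds to $w\equiv1$. Let $\mathcal W$ be the set of bounded continuous $w\ge0$ on $(0,\infty)$ with $\int(1+k^{-1})w\dd k<\infty$, and put
\[
\beta_w(y)=\int_0^\infty(y\wedge k)\,w(k)\frac{\dd k}k,\qquad
W(y)=\int_0^yw(k)\dd k,\qquad
\Gamma_w(y,y')=\int_y^{y'}(y'-k)\,w(k)\frac{\dd k}k\ge0 .
\]
The usual renormalization $y/(1+\delta y)$ has the weight
\begin{equation}\label{wd}
w_\delta(k)=\frac{2\delta k}{(1+\delta k)^3}\le\frac8{27},\qquad \int_0^\infty w_\delta(k)\frac{\dd\delta}\delta=1 .
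\end{equation}
For smooth $F$ and a test function $\phi(v)$, the decomposition of \cite{AV1,Vil} reads
\begin{equation}\label{dec}
\int\phi\,\beta_w'(F)Q(F,F)\dd v=\cL(F;w,\phi)+\cR(F;w,\phi).
\end{equation}
The first term is
\[
\cL(F;w,\phi)=\int F_*\beta_w(F)\,\cA\phi\dd v\dd v_*-\int\phi\,W(F)\,S*F\dd v,
\]
where the operator $\cA$ and the measure $S$ depend only on the kernel and are given in \eqref{A} and \eqref{S}. The second term is, for the Boltzmann and the Landau operator respectively,
\[
\cR(F;w,\phi)=\int B\,\phi\,F'_*\,\Gamma_w(F,F')\dd\sigma\dd v\dd v_*,\qquad
\cR(F;w,\phi)=4\int\phi\,w(F)F_*\,a\nabla\sqrt F\cdot\nabla\sqrt F\dd v\dd v_* .
\]
For rough $F$, formula \eqref{dec} is the definition of its left side. We denote by $Q_\delta(F)$ the distribution in $(t,x,v)$ obtained from $w=w_\delta$. It represents $Q(F,F)/(1+\delta F)^2$.

The term $\cL$ is continuous under the natural bounds, but $\cR$ is only lower semicontinuous. For this reason the solutions of \cite{Vil,AV1,AV2} are defined by the conservation of mass and by inequalities of the form
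\begin{equation}\label{mu}
\mu_\delta:=\sT\frac F{1+\delta F}-Q_\delta(F)\ge0 .
\end{equation}
This definition leaves room for a source of particles at finite values of $F$, balanced by a flux of mass to $F=\infty$. Such a source would remain in $\mu_\delta$ as $\delta\to0$.

Whether $\mu_\delta$ vanishes is discussed in the appendix of \cite{AV1}. Ars\'enio \cite{Ars} showed that the defect does not obstruct the incompressible hydrodynamic limit. The work closest to ours is that of Ars\'enio and Saint-Raymond \cite{ASR} on the Vlasov--Maxwell--Boltzmann system. They bound the defect for a given renormalization by the defect in the entropy dissipation, and the idea of comparing the two defects is theirs. To remove the renormalization we need a bound on the sum of the defects over all levels of $F$. The recent preprint \cite{LN} states that the defect vanishes for inverse power laws with $0\le\gamma\le1$, by a method that does not extend to soft potentials. We do not use it.

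\subsection{Main results}
Let $H(F)=\int F\log F\dd x\dd v$. The entropy dissipations of the two operators are
\begin{align*}
D(F)&=\frac14\int B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}\dd\sigma\dd v\dd v_*,\\
D(F)&=2\int\big|a^{1/2}\big(\sqrt{F_*}\,\nabla\sqrt F-\sqrt F\,(\nabla\sqrt F)_*\big)\big|^2\dd v\dd v_* .
\end{align*}
In the Landau case we set $D(F)=\infty$ unless $\sqrt F\in H^1_{loc}(\R^3)$. Let $\Omega=(0,\infty)\times\TT^3\times\R^3$.

\begin{defi}\label{def}
A nonnegative $F\in C([0,\infty);\text{w-}L^1(\TT^3\times\R^3))$ with $F(0)=F_0$ is an \emph{entropic solution} of \eqref{eq} if it conserves mass and momentum, its energy does not exceed that of $F_0$, and there is a measure $\nu\ge0$ on $\Omega\times(0,\infty)$ with the following two properties. For all $w\in\mathcal W$ and $0\le\phi\in C_c^\infty(\Omega)$,
\begin{equation}\label{ren}
-\int\beta_w(F)\,\sT\phi\dd t\dd x\dd v=\int(\cL+\cR)(F;w,\phi)\dd t\dd x+\int\phi(t,x,v)\,w(k)\dd\nu .
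\end{equation}
For all $T>0$,
\begin{equation}\label{ent}
H(F(T))+\int_0^T\!\!\int D(F)\dd x\dd t+\nu(\{t<T\})\le H(F_0).
\end{equation}
\end{defi}

The first theorem has three parts, on the Boltzmann equation, the Landau equation and the limit from one to the other.

\begin{thm}\label{main}
Let $F_0$ satisfy \eqref{data}.

\textbf{[Existence for the Boltzmann equation]} For every admissible singular Boltzmann kernel, \eqref{eq} has a global entropic solution. Every entropic solution satisfies
\begin{equation}\label{pv}
\partial_tF+v\cdot\nabla_xF=\lim_{\delta\to0^+}Q_\delta(F)\qquad\text{in }\mathcal D'(\Omega).
\end{equation}
More precisely, the $\mu_\delta$ in \eqref{mu} are finite nonnegative measures, $\mu_\delta(\Omega)\to0$ as $\delta\to0^+$, and for all $T>0$,
\begin{equation}\label{ent2}
H(F(T))+\int_0^T\!\!\int D(F)\dd x\dd t+\int_0^\infty\mu_\delta(\{t<T\})\frac{\dd\delta}\delta\le H(F_0).
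\end{equation}

\textbf{[Existence for the Landau equation]} The same statements hold for the Landau operator with $-3\le\gamma<0$.

\textbf{[Grazing limit]} Let $s_n\to1^-$ and $\gamma_n\to\gamma<0$, with $-3\le\gamma_n<2-2s_n$. Let $F_n$ be any entropic solution with kernel $B^{s_n,\gamma_n}$ and datum $F_0$. Then a subsequence converges strongly in $L^1((0,T)\times\TT^3\times\R^3)$, for every $T$, to an entropic solution of the Landau equation with exponent $\gamma$ and $\Lambda=\pi$. The choice $\gamma_n=1-4s_n$ gives the Coulomb case.
\end{thm}

The second theorem removes the defect completely for a generic angular kernel. Let $\mathcal B^s$ be the set of measurable $b$ with $0\le b\le b^s$. It is a complete metric space for the distance $\int|b-\tilde b|\ep^2\dd\sigma$.

\begin{thm}\label{gen}
Let $0<s<1$ and $-3<\gamma<2-2s$. There is a dense $G_\delta$ set of $b\in\mathcal B^s$ with the following two properties. First,
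\begin{equation}\label{order}
\limsup_{\theta_0\to0}\ \int_{\theta>\theta_0}b\dd\sigma\Big/\int_{\theta>\theta_0}b^s\dd\sigma=1 .
\end{equation}
Second, if $F_0$ satisfies \eqref{data} and belongs to $W^{\alpha,1}(\TT^3\times\R^3)$ for some $\alpha>0$, then every entropic solution with kernel $|z|^\gamma b$ has $\nu=0$. In particular, there is a global renormalized solution without defect measure.
\end{thm}

Let us explain the mechanism. The identity $\cR(F;1,1)=D(F)+\int F\,S*F\dd v$ of \cite{ADVW} suggests that $\cR$ and $D$ have the same defect. Its last term is quadratic in $F$, however, and is not known to be integrable in $x$. We replace the identity by the inequality
\begin{equation}\label{key}
\cR(F;w,\phi)\le D(F)+CK\int F\langle v\rangle^q\dd v,\qquad 0\le w\le1_{(0,K]},\quad 0\le\phi\le1,
\end{equation}
where $C$ depends on the support of $\phi$. The error is now linear in $F$, and $D$ has the coefficient one for every $K$. Fatou's lemma then applies to the difference $D-\cR$. The large constant $CK$ cancels in the limit, and we obtain a bound on the defect that is independent of $K$.

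\begin{rmk}
Describing the defect by a measure on the levels of the solution is an idea from the kinetic formulation of conservation laws \cite{LPT}. Requiring the defect to vanish at high levels is familiar from elliptic equations with $L^1$ data, cf.\ \cite{DMOP}. Here this vanishing is quantitative. Let $M$ be the global Maxwellian with the mass, momentum and energy of $F_0$. By \eqref{ent}, the defect for $\beta=\beta_w$ has total mass at most $\sup_k|k\beta''(k)|\,(H(F_0)-H(M))$.
\end{rmk}

\begin{rmk}
We do not prove that $\nu=0$ for the exact kernel $b^s$ or for the Landau equation, and we make no claim of uniqueness. The theorem of \cite{YZ} for small data gives a rate of convergence and allows $\gamma<-3$. We obtain neither for large data.
\end{rmk}

\subsection{Notations}
We write $\dd V=\dd\sigma\dd v\dd v_*$, $\langle v\rangle=(1+|v|^2)^{1/2}$ and $|F|_{L^1_q}=\int|F|\langle v\rangle^q\dd v$. The ball of radius $\varrho$ about the origin is $U_\varrho$, and $0\cdot\infty=0$. The definitions of $\Gamma_w$ and $\cR$ make sense, with values in $[0,\infty]$, for all bounded measurable $w,\phi\ge0$. The function $\Gamma_w$ is lower semicontinuous on $[0,\infty)^2$ and increasing in $w$. We write $\Gamma_K$ when $w=1_{(0,K]}$, and $\Gamma(y,y')=y'\log(y'/y)-y'+y$ when $w\equiv1$.

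We say that $B_n\to B$ if the $B_n$ are Boltzmann kernels, $\gamma_n\to\gamma$, $\sup_n[B_n]<\infty$ for one $q<2$, and one of the following holds:
\begin{itemize}
\item[(a)] $B$ is a Boltzmann kernel and $\int|b_n-b|\ep^2\dd\sigma\to0$;
\item[(b)] $B$ is a Landau kernel and $m_n\rightharpoonup4\Lambda\delta_0$.
\end{itemize}
An index $n$ on a functional refers to $B_n$. All kernels are admissible. In Sections \ref{s2}--\ref{s5}, $F$ and $F_n$ are nonnegative functions of $v$ alone and belong to $L^1_q(\R^3)$.

\subsection{Organization of the paper}
Inequality \eqref{key} is proved in Section \ref{s2} for small relative velocities and in Section \ref{s3} for large ones. Section \ref{s4} gives compactness in velocity, and Section \ref{s5} the lower semicontinuity of $\cR$ and $D-\cR$. The two theorems are proved in Section \ref{s6}. The Appendix treats the term $\cL$.

\section{Upper bound estimate in the singular region}\label{s2}

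\subsection{Taylor expansion and symmetry}
Let $p$ range over the unit circle of $z^\perp$, with normalized measure $\dd p$. Then $b\dd\sigma=\ep^{-2}\dd p\dd m$ and
\[
v'=v-\ep^2z+\ep c|z|p .
\]
We also set $v^-=v-(\ep/c)|z|p$, so that $|v'-v_*|=c|z|$ and $|v^--v_*|=|z|/c$. The next lemma is the change of variable behind the cancellation lemma of \cite{ADVW}.

\begin{lem}\label{cv}
Fix $v_*$ and $\ep$. The map $\mathcal C_\ep:(v,p)\mapsto(v',\,cp-\ep z/|z|)$ is a diffeomorphism of $\{v\ne v_*\}$ that multiplies the measure $\dd p\dd v$ by $c^3$, and
\[
\int G(v,v')\dd p\dd v=c^{-3}\int G(v^-,v)\dd p\dd v .
\]
\end{lem}
\begin{proof}
The map rotates the orthonormal pair $(z/|z|,p)$ in its own plane by $\theta/2$, which preserves the invariant measure on such pairs. It multiplies $|z|$ by $c$. If $(v',p')$ is the image, then $v=v'-(\ep/c)|v'-v_*|p'$.
\end{proof}

Since $\int p\dd p=0$, Taylor expansion gives
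\begin{equation}\label{tay}
\Big|\int(\phi(v')-\phi(v))\dd p\Big|+\Big|\int(\phi(v^-)-\phi(v))\dd p\Big|\le C\|\phi\|_{C^2}\min\{\ep^2(|z|+|z|^2),1\}.
\end{equation}
Moreover $|v'-v|=\ep|z|$, and $\ep^{-2}1_{\ep|z|\ge1}\le\min\{|z|^2,\ep^{-2}\}$. Hence \eqref{adm} and Lemma \ref{cv} give, for a Boltzmann kernel,
\begin{equation}\label{long}
\int B\,\big(1_{U_\varrho}(v)+1_{U_\varrho}(v')\big)1_{|v-v'|\ge1}\dd\sigma\dd v\le C_\varrho[B]\langle v_*\rangle^q .
\end{equation}
The objects in the definition of $\cL$ are
\begin{gather}
\cA\phi(v,v_*)=|z|^\gamma\int\ep^{-2}\Big(\int(\phi(v')-\phi(v))\dd p\Big)\dd m,\label{A}\\
S=\kappa\,(3+\gamma)|z|^\gamma,\qquad \kappa=\int\frac{c^{-3-\gamma}-1}{(3+\gamma)\ep^2}\dd m\le C[B].\label{S}
\end{gather}
Integrands are extended by continuity to $\ep=0$ and to $\gamma=-3$, and $(3+\gamma)|z|^\gamma$ means $4\pi\delta_0$ when $\gamma=-3$. For a Landau kernel these formulas give $\cA\phi=a:\nabla^2\phi+2(\nabla\cdot a)\cdot\nabla\phi$ and $S=-\partial_{ij}a_{ij}$.

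\subsection{Operator splitting}
Fix a smooth nonincreasing $\psi$ with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. For $\eta>0$ let $\Phi_\eta(r)=r^\gamma\psi(r/\eta)$ and $\Phi^\eta(r)=r^\gamma-\Phi_\eta(r)$. As in \cite{YZ}, a lower or upper index $\eta$ on $B,a,D,\cR$ means that $|z|^\gamma$ is replaced by $\Phi_\eta(|z|)$ or $\Phi^\eta(|z|)$. Put
\[
S^\eta(z)=\int\ep^{-2}\big(c^{-3}\Phi^\eta(|z|/c)-\Phi^\eta(|z|)\big)\dd m,\qquad S_\eta=S-S^\eta .
\]
Then $|S^\eta|\le C_\eta[B]\langle z\rangle^q$, and $S^\eta=-\partial_{ij}a^\eta_{ij}$ in the Landau case. If $b$ is integrable, Lemma \ref{cv} gives
\begin{equation}\label{canc}
\int B^\eta g_*(h'-h)\dd V=\int g\,S^\eta*h\dd v,\qquad g,h\in L^1_q .
\end{equation}
Since $r^3\Phi^\eta(r)$ is nondecreasing, $S^\eta\ge0$. It coincides with $S$ for $|z|\ge2\eta$, and both have mass $4\pi\kappa(2\eta)^{3+\gamma}$ in $U_{2\eta}$. Thus
\begin{equation}\label{Seta}
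\operatorname{supp}S_\eta\subset\overline{U_{2\eta}},\qquad S_\eta(\R^3)=0,\qquad |S_\eta|(\R^3)\le C[B]\eta^{3+\gamma}.
\end{equation}

\subsection{A pointwise inequality}
The next lemma is the source of \eqref{key}.

\begin{lem}\label{pt}
Let $y,y',y_*,y'_*\ge0$, $K>0$ and $\omega,\omega_*\in[0,1]$. Set $Y=\omega(y'\wedge K-y\wedge K)$ and $Y_*=\omega_*(y'_*\wedge K-y_*\wedge K)$. Then
\[
\omega y'_*\Gamma_K(y,y')+\omega_*y'\Gamma_K(y_*,y'_*)+Y(y'_*-y_*)+Y_*(y'-y)-YY_*\le\Gamma(yy_*,y'y'_*).
\]
\end{lem}
\begin{proof}
Suppose first that the four numbers are positive. We claim that
\begin{equation}\label{one}
y'\log(1+Y/y)\ge Y+\omega\Gamma_K(y,y').
\end{equation}
The left side is concave in $\omega$, the right side is linear, and both vanish at $\omega=0$. So we may take $\omega=1$. If $y\le K$, there is equality. If $y,y'\ge K$, both sides vanish. If $y'<K<y$, then $Y<0$, so $1+Y/y\ge1+Y/K=y'/K$, while the right side equals $y'\log(y'/K)$. This proves \eqref{one}.

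For every $Z>0$ we have $\Gamma(yy_*,y'y'_*)\ge y'y'_*\log Z-yy_*(Z-1)$, as one sees by maximizing in $Z$. Choose $Z=(1+Y/y)(1+Y_*/y_*)$. Then $yy_*(Z-1)=Yy_*+Y_*y+YY_*$, and \eqref{one} applied to each factor gives the result.

In general, add $\tau>0$ to the four numbers and let $\tau\to0$. The left side is lower semicontinuous. The right side converges to its value at $\tau=0$. In the only doubtful case, $yy_*=y'y'_*=0$, it is $O(\tau|\log\tau|)$.
\end{proof}

Let $\omega(v,v')\in[0,1]$ be symmetric in its arguments. Put $\omega_*=\omega(v_*,v'_*)$, $h=F\wedge K$, $Y=\omega(h'-h)$ and $Y_*=\omega_*(h'_*-h_*)$. Let $\tilde B=\tilde\Phi(|z|)\tilde b(\theta)$ with $0\le\tilde\Phi\le C\langle z\rangle^q$ and $\tilde b\ge0$ integrable, and let $\tilde D$ be its dissipation. We integrate Lemma \ref{pt} against $\tilde B\dd V$. The last three terms on the left are integrable by Lemma \ref{cv}. The measure is invariant under the exchange of the two particles, and under the exchange of primed and unprimed velocities, which changes the sign of $Y$. The right side integrates to $2\tilde D(F)$. We obtain
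\begin{equation}\label{int}
\int\tilde B\,\omega F'_*\Gamma_K(F,F')\dd V\le\tilde D(F)+2\int\tilde BF_*Y\dd V+\frac12\int\tilde B\,YY_*\dd V .
\end{equation}

\subsection{Upper bound of $\cR_\eta$}
Let $\operatorname{osc}_F(r)=\sup_{|y|\le r}|F(\cdot+y)-F|_{L^1}$.

\begin{prop}\label{sing}
Let $B$ be a Boltzmann kernel, $0\le w\le1_{(0,K]}$ and $0\le\phi\le1$. For every $\eta>0$,
\[
\cR_\eta(F;w,\phi)\le D_\eta(F)+C[B]K\eta^{3+\gamma}\operatorname{osc}_F(2\eta).
\]
\end{prop}
\begin{proof}
By monotone convergence we may assume that $b$ is integrable, and replace $B_\eta$ by $\tilde B=B^{\eta'}-B^\eta$ with $0<\eta'<\eta$. Take $\omega=1$ in \eqref{int}. By symmetry $\int\tilde BYY_*\dd V=-2\int\tilde Bh_*Y\dd V$. With $g=2F-h$ and \eqref{canc}, the last two terms of \eqref{int} add up to
\[
\int\tilde Bg_*(h'-h)\dd V=\int g\,(S_\eta-S_{\eta'})*h\dd v .
\]
Since $S_\eta$ has mean zero,
\[
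\int g\,S_\eta*h\dd v=\iint\big(g(v+y)-g(v)\big)h(v)\dd v\,S_\eta(\dd y).
\]
Now $0\le h\le K$ and $\operatorname{osc}_g\le2\operatorname{osc}_F$, so \eqref{Seta} gives the stated bound. The same bound holds for $S_{\eta'}$ because $3+\gamma\ge0$.
\end{proof}

\section{Upper bound estimate in the regular region}\label{s3}

\subsection{Upper bound of $\cR$}
The function $S$ is not integrable at infinity when $\gamma>-3$, so we localize in $v$ through the factor $\omega$.

\begin{thm}\label{up}
Let $B$ be a Boltzmann kernel, $0\le w\le1_{(0,K]}$ and $0\le\phi\le1_{U_\varrho}$. Then
\[
\cR(F;w,\phi)\le D(F)+C_\varrho[B]K|F|_{L^1_q}.
\]
\end{thm}
\begin{proof}
Take $\eta=4(\varrho+2)$. By Proposition \ref{sing} it suffices to compare $\cR^\eta$ with $D^\eta$, and we may assume that $b$ is integrable. Let $\chi=1_{U_\varrho}$, and let $\zeta\in C_c^\infty(U_{\varrho+2})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ on $U_{\varrho+1}$. Set
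\[
\omega=\zeta\zeta'+\chi(1-\zeta')+\chi'(1-\zeta).
\]
This equals $1$ if $v$ or $v'$ lies in $U_\varrho$, and equals $\zeta\zeta'$ otherwise. In particular $\phi\le\omega\le1$.

Each of $v,v'$ is at distance $|z|$ or $c|z|$ from each of $v_*,v'_*$. On the support of $B^\eta$ this distance exceeds the diameter of $U_{\varrho+2}$, so $\omega\omega_*=0$ there. Hence \eqref{int} gives
\[
\cR^\eta(F;w,\phi)\le D^\eta(F)+2\int B^\eta F_*\zeta\zeta'(h'-h)\dd V+2K\int B^\eta F_*(\chi+\chi')1_{|v-v'|\ge1}\dd V .
\]
The last term is estimated by \eqref{long}. By Lemma \ref{cv}, the middle integral equals $\int F_*h\zeta\,\mathcal N\dd v\dd v_*$, where
\[
\mathcal N=\int\ep^{-2}\big(c^{-3}\Phi^\eta(|z|/c)\zeta(v^-)-\Phi^\eta(|z|)\zeta(v')\big)\dd p\dd m .
\]
This vanishes for $|z|\le1$. By \eqref{tay} and \eqref{adm}, $|\mathcal N-\zeta S^\eta|\le C_\varrho[B]|z|^q$. Thus $|\mathcal N|\le C_\varrho[B]\langle v_*\rangle^q$ on the support of $\zeta$, and $h\le K$ finishes the proof.
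\end{proof}

\subsection{Relation between $\cR^\eta$ and $D^\eta$}
In the regular region the identity of \cite{ADVW} holds without any assumption on the size of $F$.

\begin{lem}\label{id}
Let $B$ be a Boltzmann kernel, or let $B$ be a Landau kernel with $\sqrt F\in H^1_{loc}$ and $\cR^\eta(F;1,1)<\infty$. Then
\[
D^\eta(F)=\cR^\eta(F;1,1)-\int F\,S^\eta*F\dd v .
\]
\end{lem}
\begin{proof}
In the Boltzmann case, integrate
\[
\Gamma(FF_*,F'F'_*)=F'_*\Gamma(F,F')+F'\Gamma(F_*,F'_*)+(F'-F)(F'_*-F_*)
\]
against $B^\eta1_{\theta>\theta_0}\dd V$, use the symmetries and \eqref{canc}, and let $\theta_0\to0$.

In the Landau case, expanding the square gives $D^\eta=\cR^\eta-\int a^\eta\nabla F\cdot(\nabla F)_*\dd v\dd v_*$. The last integral converges absolutely by the Cauchy--Schwarz inequality. Insert the cutoff $\psi((|v|^2+|v_*|^2)/N^2)$ and integrate by parts in $v$ and $v_*$. Since $|a^\eta|\le C\langle z\rangle^2$ and $|\nabla a^\eta|\le C\langle z\rangle$, the terms with a derivative on the cutoff are bounded by $C\int_{|v|^2+|v_*|^2\ge N^2}FF_*\dd v\dd v_*$. This tends to zero as $N\to\infty$.
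\end{proof}

\section{Coercivity estimate}\label{s4}

The argument of this section follows \cite{ADVW,AV1}. Assume that $B_n\to B$ and that $D_n(F_n)+|F_n|_{L^1_q}$ is bounded. Let $u_n=\sqrt{F_n}$. Since $\Gamma(y,y')\ge(\sqrt{y'}-\sqrt y)^2$, Lemma \ref{id} and the exchange of primed and unprimed velocities give
\begin{equation}\label{sq}
\sup_n\int B_n^\eta\,F_{n*}(u_n'-u_n)^2\dd V<\infty\qquad\text{for every }\eta>0 .
\end{equation}
We recall the following estimate from \cite{ADVW}. If $g\ge0$, $|g|_{L^1}\ge\lambda^{-1}$ and $\int g(1+|v|+|\log g|)\dd v\le\lambda$, then for $u\in L^2$,
\begin{equation}\label{advw}
\int b\,g_*(u'-u)^2\dd V\ge C_\lambda^{-1}\int|\hat u(\xi)|^2\Big(\int\min\{|\xi|^2,\ep^{-2}\}\dd m\Big)\dd\xi .
\end{equation}

\begin{prop}\label{comp}
Let $B_n\to B$ with $B$ singular. Suppose that $F_n\rightharpoonup F$ weakly in $L^1$ and that
\[
\mathcal E_n:=D_n(F_n)+\int F_n(1+|v|^2+|\log F_n|)\dd v
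\]
is bounded. Then $F_n\to F$ strongly in $L^1$.
\end{prop}
\begin{proof}
This is clear if $F=0$. Otherwise every point is the center of a ball $U$ whose closure is disjoint from some compact set $A$ with $\int_AF\dd v>0$. Let $\zeta\in C_c^\infty(U)$ and $g_n=F_n1_A$. If $v_*\in A$ and $v$ or $v'$ lies in $U$, then $|z|$ is bounded from above and below. Therefore \eqref{sq} and
\[
((\zeta u_n)'-\zeta u_n)^2\le2(\zeta')^2(u_n'-u_n)^2+2F_n(\zeta'-\zeta)^2
\]
show that $\int b_ng_{n*}((\zeta u_n)'-\zeta u_n)^2\dd V$ is bounded. By \eqref{advw},
\[
\limsup_n\int_{|\xi|>N}|\widehat{\zeta u_n}|^2\dd\xi\le C\Big(\int\min\{N^2,\ep^{-2}\}\dd m\Big)^{-1},
\]
which tends to zero as $N\to\infty$. So $u_n$ is precompact in $L^2_{loc}$. With the bound on the energy, $F_n$ is precompact in $L^1$.
\end{proof}

\section{Lower semicontinuity}\label{s5}

In this section we assume that
\begin{equation}\label{hyp}
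B_n\to B,\qquad F_n\to F\ \text{ in }L^1_q,\qquad\sup_nD_n(F_n)<\infty .
\end{equation}

\subsection{Lower semicontinuity of $\cR^\eta$}

\begin{lem}\label{lsc}
In case (b), $\sqrt F\in H^1_{loc}$. In both cases, for $\eta>0$ and all bounded continuous $w\ge0$ on $(0,\infty)$ and $\phi\ge0$ on $\R^3$,
\[
\cR^\eta(F;w,\phi)\le\liminf_n\cR_n^\eta(F_n;w,\phi).
\]
\end{lem}
\begin{proof}
We may pass to subsequences along which the lower limit is a limit. In case (a) we can assume that $F_n\to F$ and $b_n\to b$ almost everywhere, and Fatou's lemma applies.

In case (b), let $\ep_n(\tau)$, $0<\tau<1$, be the quantile function of $m_n/m_n(I)$. Then $\ep_n(\tau)\to0$ for each $\tau$. Let $u=\sqrt F$. With $v'$ computed from $\ep_n(\tau)$, define
\[
X_n(v,v_*,p,\tau)=\sqrt{F_n(v_*)}\ \frac{u_n(v')-u_n(v)}{\ep_n(\tau)} .
\]
By \eqref{sq}, $X_n$ is bounded in $L^2(\dd p\dd\tau\dd v\dd v_*)$ over each compact subset of $\{v\ne v_*\}$. We may assume that it converges weakly there to some $X$.

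\emph{Step 1: Identification of $X$.} Let $\Theta(v,v_*,p,\tau)$ be smooth for $0\le\tau\le1$ and supported over such a compact set. By Lemma \ref{cv},
\[
\int\sqrt{F_{n*}}\,X_n\Theta=\int F_{n*}\,u_n\,\frac{c^{-3}\,\Theta\circ\mathcal C_{\ep_n}^{-1}-\Theta}{\ep_n}.
\]
The map $\mathcal C_\ep$ is smooth in $\ep$, and $\mathcal C_0$ is the identity. So the quotients are uniformly bounded, are supported in a fixed compact set, and converge pointwise to some $\Theta^*$. Hence $\int\sqrt{F_*}X\Theta=\int F_*u\,\Theta^*$. The same computation with a fixed smooth $\tilde u$ in place of $u_n$ gives $\int F_*\tilde u\,\Theta^*=\int F_*|z|\,p\cdot\nabla\tilde u\,\Theta$. Integrating by parts and letting $\tilde u\to u$ in $L^1_{loc}$, we find
\begin{equation}\label{X}
\int\sqrt{F_*}\,X\Theta=-\int F_*\,u\ \nabla_v\cdot\Big(\int|z|\,p\,\Theta\dd p\dd\tau\Big)\dd v\dd v_* .
\end{equation}

Assume $F\neq0$. Given a small ball $U$, choose $0\le\zeta\in C_c^\infty$ supported away from $\overline U$ with $\int F\zeta\dd v>0$. Take $\Theta=\zeta(v_*)\,p\cdot E(v)/|z|$ with $E\in C_c^\infty(U;\R^3)$. Since $\int p\otimes p\dd p=\Pi/2$, \eqref{X} gives
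\[
\Big|\int u\,\nabla\cdot(PE)\dd v\Big|\le C|E|_{L^2},\qquad P(v)=\int F_*\zeta_*\,\Pi(v-v_*)\dd v_* .
\]
The matrix $P$ is smooth on $\overline U$. It is positive definite because $F\zeta\dd v$ does not charge lines. Hence $u\in H^1(U)$, and so $u\in H^1_{loc}$. Now \eqref{X} shows that $X=\sqrt{F_*}\,|z|\,p\cdot\nabla u$ on $\{F_*>0\}$.

\emph{Step 2: Passage to the limit.} Exchanging primed and unprimed velocities, we have
\[
\cR_n^\eta(F_n;w,\phi)\ge\int_{\{FF_*>0\}}\lambda_nX_n^2,\qquad
\lambda_n=m_n(I)\,\Phi_n^\eta(|z|)\,\phi(v')\,\frac{\Gamma_w(F_n',F_n)}{(u_n'-u_n)^2}.
\]
The quotient $\Gamma_w(y',y)/(\sqrt{y'}-\sqrt y)^2$ is continuous on $(0,\infty)^2$ with the value $2w(y)$ on the diagonal. We set it to zero if $yy'=0$. By Lemma \ref{cv} and the density of $C_c$ in $L^1$, $F_n(v')\to F(v)$ locally in measure. So along a subsequence $\lambda_n\to\lambda:=8\Lambda\Phi^\eta\phi\,w(F)$ almost everywhere on $\{FF_*>0\}$. On this set $\sqrt{\lambda_n\wedge N}\,X_n\rightharpoonup\sqrt{\lambda\wedge N}\,X$ locally in $L^2$, for each $N$. Therefore
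\[
\liminf_n\cR_n^\eta(F_n;w,\phi)\ge\int_{\{FF_*>0\}}\lambda X^2=\cR^\eta(F;w,\phi).
\]
In the last equality we used that $\nabla u=0$ almost everywhere on $\{F=0\}$.
\end{proof}

\subsection{Lower semicontinuity of $D-\cR$}

\begin{prop}\label{gap}
Assume \eqref{hyp}. Let $w\in C_c((0,\infty))$ and $\phi\in C_c(\R^3)$ take values in $[0,1]$. Then
\begin{gather*}
\cR(F;w,\phi)\le\liminf_n\cR_n(F_n;w,\phi)<\infty,\\
D(F)-\cR(F;w,\phi)\le\liminf_n\big(D_n(F_n)-\cR_n(F_n;w,\phi)\big).
\end{gather*}
\end{prop}
\begin{proof}
The first line follows from Theorem \ref{up} and from Lemma \ref{lsc} with $\eta\to0$. For the second, let $\eta\le1$. Proposition \ref{sing} and Lemma \ref{id} give
\begin{align*}
D_n(F_n)-\cR_n(F_n;w,\phi)\ge{}&\cR_n^\eta(F_n;1-w,1)+\cR_n^\eta(F_n;w,1-\phi)\\
&-\int F_n\,S_n^\eta*F_n\dd v-C\operatorname{osc}_{F_n}(2\eta),
\end{align*}
with $C$ independent of $n$ and $\eta$. Lemma \ref{lsc} applies to the first two terms. The third converges, since $S_n^\eta\to S^\eta$ pointwise and $|S_n^\eta|\le C_\eta\langle z\rangle^q$. The fourth converges as well. The same two lemmas show that $\cR^\eta(F;1,1)<\infty$, so Lemma \ref{id} holds for $F$. Thus
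\[
\liminf_n\big(D_n(F_n)-\cR_n(F_n;w,\phi)\big)\ge D^\eta(F)-\cR^\eta(F;w,\phi)-C\operatorname{osc}_F(2\eta).
\]
Let $\eta\to0$, using monotone convergence and the continuity of translations in $L^1$.
\end{proof}

\section{Existence and grazing limit}\label{s6}

\subsection{A priori estimate}
The negative part of $F\log F$ is controlled by the energy. So \eqref{ent} implies that every entropic solution satisfies
\begin{equation}\label{ap}
\sup_{t\ge0}\int F(1+|v|^2+|\log F|)\dd x\dd v+\int_0^\infty\!\!\int D(F)\dd x\dd t+\|\nu\|\le C_0,
\end{equation}
where $C_0$ depends only on a bound for the integral in \eqref{data}.

We use the averaging lemma in the following form \cite{DLM,PS}. Let $g_n$ be bounded in $L^\infty(\Omega)$. Suppose that $\sT g_n$ is, locally, a sum of $v$-derivatives of order at most two of uniformly bounded measures. Then $\int g_n\zeta\dd v$ is precompact in $L^1_{loc}$ for each $\zeta\in C_c^\infty(\R^3)$.

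\begin{lem}\label{weak}
Let $F_n$ be entropic solutions with $\sup_n[B_n]<\infty$ that satisfy \eqref{ap} uniformly. Along a subsequence, for every $T$, $F_n\to F$ in $C([0,T];\text{\rm w-}L^1)$, and $\int F_n\zeta\dd v\to\int F\zeta\dd v$ in $L^1((0,T)\times\TT^3)$ for all $\zeta\in L^\infty(\R^3)$.
\end{lem}
\begin{proof}
Let $g_n=F_n/(1+\delta F_n)$. By \eqref{ap}, $\sup_{n,t}\|F_n(t)-g_n(t)\|_{L^1}\to0$ as $\delta\to0$. Let $0\le\phi\in C_c^\infty(\TT^3\times\R^3)$. We drop the nonnegative terms in \eqref{ren} and use Proposition \ref{lin}. For almost all $t_1<t_2$ this gives
\begin{equation}\label{sup}
\int(g_n(t_2)-g_n(t_1))\phi\dd x\dd v\ge-C_{\delta,\phi}(t_2-t_1).
\end{equation}
Hence $\int(F_n(t_2)-F_n(t_1))\phi\ge-o(1)$ as $t_2-t_1\to0^+$, uniformly in $n$. By weak continuity this holds for all times. By the bound on the energy it also holds for $\|\phi\|_\infty-\phi$, and conservation of mass then gives the opposite inequality. The first claim follows from the theorems of Arzel\`a--Ascoli and Dunford--Pettis.

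By \eqref{ren}, $\sT g_n$ is the sum of the term $\cL_n$ and a nonnegative measure. These measures are bounded in $\mathcal D'(\Omega)$, hence locally bounded in mass. By Proposition \ref{lin} the averaging lemma applies to $g_n$. Letting $\delta\to0$ and using \eqref{ap}, we get the second claim.
\end{proof}

\subsection{Stability}

\begin{prop}\label{stab}
Let $B_n\to B$ with $B$ singular, and let $F_n$ be entropic solutions with kernels $B_n$ and datum $F_0$. A subsequence converges in $L^1((0,T)\times\TT^3;L^1_q)$, for every $T$, to an entropic solution with kernel $B$.
\end{prop}
\begin{proof}
Take the subsequence and the limit $F$ from Lemma \ref{weak}. The initial condition and the statements on mass, momentum and energy pass to the limit.

\emph{Step 1: Strong convergence.} We may assume that, for almost every $(t,x)$, the averages against a countable dense subset of $C_c(\R^3)$ converge. The functions $\mathcal E_n(t,x)$ of Proposition \ref{comp} are bounded in $L^1((0,T)\times\TT^3)$. Suppose that $|F_n-F|_{L^1}$ does not tend to zero in measure. Then for some $\alpha>0$ and infinitely many $n$, the set where $|F_n-F|_{L^1}\ge\alpha$ and $\mathcal E_n\le1/\alpha$ has measure at least $\alpha$. The points lying in infinitely many of these sets form a set of positive measure. This contradicts Proposition \ref{comp}.

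The densities $\int F_n\dd v$ converge in $L^1$, the energy is bounded and $q<2$. So we get convergence in $L^1((0,T)\times\TT^3;L^1_q)$. Passing to a subsequence, $F_n(t,x,\cdot)\to F(t,x,\cdot)$ in $L^1_q$ for almost every $(t,x)$.

\emph{Step 2: Two applications of Fatou's lemma.} Let $w\in C_c((0,\infty))$ and $\phi\in C_c^\infty(\Omega\cap\{t<T\})$ take values in $[0,1]$. We omit the arguments of the functionals, and integrals are over $(0,T)\times\TT^3$. For almost every $(t,x)$ we have $\liminf D_n<\infty$, so $D$ and $\cR$ are finite there by Proposition \ref{gap}.

Fix $\alpha>0$. By Theorem \ref{up} there is $C$ such that both
\[
\cR_n+\alpha D_n\qquad\text{and}\qquad(1+\alpha)D_n-\cR_n+C|F_n|_{L^1_q}
\]
are at least $\alpha D_n\ge0$. At a given point $(t,x)$, a subsequence along which one of them is bounded therefore satisfies \eqref{hyp}. By Proposition \ref{gap}, their lower limits are at least $\cR$ and $D-\cR+C|F|_{L^1_q}$ respectively. Apply Fatou's lemma, cancel the terms containing $C$ by Step 1, and let $\alpha\to0$. This gives
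\begin{equation}\label{fat}
\int\cR\le\liminf_n\int\cR_n<\infty,\qquad\int(D-\cR)\le\liminf_n\int(D_n-\cR_n).
\end{equation}

\emph{Step 3: Construction of $\nu$.} By Step 1 and Proposition \ref{lin}, $\int\cL_n\to\int\cL$. So \eqref{ren} for $F_n$ yields
\begin{equation}\label{ell}
\ell(w,\phi):=-\int_\Omega\beta_w(F)\sT\phi-\int(\cL+\cR)=\lim_n\Big(\int\cR_n+\int\phi w\dd\nu_n\Big)-\int\cR .
\end{equation}
The form $\ell$ extends bilinearly to $C_c((0,\infty))\times C_c^\infty(\Omega)$. It is nonnegative on nonnegative pairs by \eqref{fat}. Hence $\ell(w,\phi)=\int\phi w\dd\nu$ for a Radon measure $\nu\ge0$. This is \eqref{ren} for $w\in C_c$. A general $w\in\mathcal W$ is an increasing limit of such weights. The terms with $\cR$ and $\nu$ then converge by monotone convergence, and the others by Proposition \ref{lin} and $|\beta_w|\le|w|_{L^1}$.

\emph{Step 4: The entropy inequality.} Since $\phi w\le1_{t<T}$, \eqref{ent} for $F_n$ implies
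\[
H(F_n(T))+\int(D_n-\cR_n)+\Big(\int\cR_n+\int\phi w\dd\nu_n\Big)\le H(F_0).
\]
The entropy is weakly lower semicontinuous on sets of bounded energy. By \eqref{fat} and \eqref{ell},
\[
H(F(T))+\int D+\int\phi w\dd\nu\le H(F_0).
\]
Letting $\phi\uparrow1_{t<T}$ and $w\uparrow1$ gives \eqref{ent}.
\end{proof}

\subsection{Global existence and the limit}

\begin{proof}[Proof of Theorem \ref{main}]
We start from the theorem of DiPerna and Lions \cite{DL1,DL2}; see \cite{BGL} for the torus. For $-3<\gamma<2$ and integrable $b$, there is a nonnegative $F\in C([0,\infty);\text{w-}L^1)$ with datum $F_0$ that conserves mass and momentum and satisfies the energy and entropy inequalities. Its gain and loss terms divided by $1+F$ are locally integrable, and $\sT\beta(F)=\beta'(F)Q(F,F)$ whenever $\beta\in C^1$ and $|\beta'(y)|\le C/(1+y)$. Then \eqref{dec} holds with absolutely convergent terms for $w\in C_c$. By the extension to $\mathcal W$ in Step 3 above, $F$ is an entropic solution with $\nu=0$.

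Given a singular Boltzmann kernel, apply Proposition \ref{stab} to these solutions with $b_n=b1_{\theta>1/n}$ and $\gamma_n=\max\{\gamma,-3+1/n\}$. This proves existence for the Boltzmann equation.

In the third part, fix $q$ with $\max\{\gamma+2,0\}<q<2$. After discarding finitely many terms, \eqref{ms} shows that $B^{s_n,\gamma_n}$ converges in the sense (b) to the Landau kernel with $\Lambda=\pi$. So Proposition \ref{stab} gives the grazing limit. Applied to $(\Lambda/\pi)B^{s_n,\gamma}$, it gives existence for the Landau equation.

Finally, let $F$ be any entropic solution. By \eqref{ren}, $\mu_\delta$ is the projection of $w_\delta\nu$ on $\Omega$. The measure $\nu$ is finite, and $w_\delta\to0$ boundedly on $(0,\infty)$. Hence $\mu_\delta(\Omega)\to0$. Since $F/(1+\delta F)\to F$ in $L^1_{loc}$, we get \eqref{pv}. Inequality \eqref{ent2} follows from \eqref{wd} and \eqref{ent}.
\end{proof}

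\subsection{Vanishing of the defect for generic kernels}
Let $s,\gamma$ be as in Theorem \ref{gen}, and fix $\max\{\gamma+2s,0\}<q<2$. Let $\mathcal K_j$ be the set of data for which the $W^{1/j,1}$ norm and the integral in \eqref{data} are at most $j$. It is precompact in $L^1$. Recall that $w_1>0$ is the weight of $y/(1+y)$.

\begin{lem}\label{usc}
Let $b_n\to b$ in $\mathcal B^s$, where $b=0$ for $\theta\le\theta_0$ and $\theta_0>0$. Let $F_n$ be entropic solutions with kernels $|z|^\gamma b_n$ and data in $\mathcal K_j$. Then $\int\phi w_1\dd\nu_n\to0$ for every $0\le\phi\in C_c^\infty(\Omega)$.
\end{lem}
\begin{proof}
We adapt the propagation of compactness of Lions \cite{Lio}. It suffices to argue along a subsequence. So we assume that the data converge in $L^1$ to some $F_0$, that the conclusions of Lemma \ref{weak} hold, and that $F_n$ generates a Young measure. A bar denotes the weak limit of a function of $F_n$.

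Split $B_n=B_n^\flat+B_n^\sharp$ according to $\theta>\theta_0$ and $\theta\le\theta_0$. Then $[B_n^\sharp]\to0$, by $m_n^\sharp(I)\to0$ for bounded $r$ and by \eqref{ms} for large $r$. Write the operator with kernel $B_n^\flat$ as $G_n-F_nL_n$, where $G_n$ is the gain term.

\emph{Step 1: The cutoff part.} By Lemma \ref{weak}, $L_n\to L$ in $L^1_{loc}(\overline\Omega)$. For $N>1$ we have the usual inequality
\begin{equation}\label{dl}
G_n\le NF_nL_n+e_n/\log N,\qquad e_n\ge0,\quad\int e_n\dd v\le4D_n(F_n).
\end{equation}
It also holds for the part of the kernel that is removed when $|z|^\gamma$ is replaced by $\Phi^\eta-\Phi^{1/\eta}$. So the corresponding part of $G_n$ tends to zero locally in measure as $\eta\to0$, uniformly in $n$. In the remaining part we can replace $b_n1_{\theta>\theta_0}$ by $b$, at the cost $o(1)|F_n|_{L^1}^2$ in $L^1(\R^3)$.

The resulting gain operator is bounded from $L^1\times L^1$ to $L^1$, and from $L^2\times L^2$ to $H^1$ on functions with a fixed compact support \cite{Lio,BD}. Hence it turns weak convergence in $L^1(\R^3)$ into strong convergence. Arguing as in Step 1 of Proposition \ref{stab}, we find that $G_n$ converges locally in measure to some $G\ge0$.

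Let $0\le w\in C_c$ or $w=w_1$. By \eqref{dl}, $\beta_w'(F_n)G_n$ is locally equi-integrable. By Proposition \ref{lin}, $\cL_n^\sharp\to0$. So \eqref{ren} gives in the limit
\begin{equation}\label{lim}
\sT\overline{\beta_w}=\overline{\beta_w'}\,G-\overline{F\beta_w'}\,L+\lambda^w,\qquad
\int\phi\dd\lambda^w=\lim_n\Big(\int\cR_n^\sharp\dd t\dd x+\int\phi w\dd\nu_n\Big).
\end{equation}

\emph{Step 2: The equation for $F$.} Theorem \ref{up} for $B_n^\sharp$ and \eqref{ap} give $\lambda^w(\Omega)\le C_0$ for all $w\in C_c$ with $0\le w\le1$. Choose such weights $w^i$, supported in $(4^i,4^{i+1})$, with $\int w^i\dd k/k=1$. By linearity $\sum_i\lambda^{w^i}(\Omega)\le C_0$. The functions $\beta_i=\beta_{w^i}$ satisfy $\beta_i(y)\uparrow y$ and $\beta_i'\uparrow1$.

Along almost every characteristic line, \eqref{lim} is an equation between measures in $t$, and the mass of its last term for $w=w^i$ tends to zero as $i\to\infty$. Since $y\beta_i'\le\beta_i$, the function $\overline{\beta_i}\exp\int_0^tL$ is nondecreasing on the line. The same is then true of $F\exp\int_0^tL$, so $F$ is locally bounded there. By monotone convergence, $F$ is absolutely continuous on almost every line, and $\sT F=G-FL$.

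\emph{Step 3: Conclusion.} Let $\beta(y)=y/(1+y)$ and $\Delta=\beta(F)-\overline\beta\ge0$. The function $\beta'$ is convex, and $\beta+y\beta'$ is concave. Jensen's inequality gives, on almost every line,
\[
\sT\Delta+\lambda^{w_1}=\big(\beta'(F)-\overline{\beta'}\big)G+\big(\overline{F\beta'}-F\beta'(F)\big)L\le L\Delta .
\]
Each $F_n$ attains its datum strongly in $L^1$, by weak continuity, \eqref{ent} and the strict convexity of $H$. So \eqref{sup} holds with $t_1=0$, and $\int\overline\beta(t)\phi\ge\int\beta(F_0)\phi-C_\phi t$ for almost every $t$. On the other hand $\limsup_{t\to0}\int\beta(F(t))\phi\le\int\beta(F_0)\phi$ by concavity. Hence $\Delta(0^+)=0$ on almost every line. Gronwall's lemma gives $\Delta=0$ and $\lambda^{w_1}=0$. By \eqref{lim} this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}]
Choose $0\le\phi_j\in C_c^\infty(\Omega)$ with $\phi_j\uparrow1$. Consider the set of $b\in\mathcal B^s$ such that $\int\phi_jw_1\dd\nu\le1/j$ for all entropic solutions with data in $\mathcal K_j$, and let $\mathcal U_j$ be its interior. By Lemma \ref{usc}, $\mathcal U_j$ contains every $b$ that vanishes near $\theta=0$. So it is dense.

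Let $\mathcal V_j$ be the set of $b$ for which the ratio in \eqref{order} exceeds $1-1/j$ for some $\theta_0<1/j$. It is open. It contains every $b$ that equals $b^s$ near $\theta=0$, so it is dense too.

By Baire's theorem, $\bigcap_j(\mathcal U_j\cap\mathcal V_j)$ is a dense $G_\delta$ set. Its elements satisfy \eqref{order}, so they are singular and Theorem \ref{main} provides solutions. A datum as in the statement lies in $\mathcal K_j$ for all large $j$. Hence $\int w_1\dd\nu=0$, and $\nu=0$.
\end{proof}

\section{Appendix}

We prove the estimate on $\cL$ used in Section \ref{s6}. It is a uniform version of estimates in \cite{AV1,AV2}.

\begin{prop}\label{lin}
For $w\in\mathcal W$ and $\phi\in C_c^2(U_\varrho)$,
\[
|\cL(F;w,\phi)|\le C_\varrho[B]\,|w|_{L^1}\|\phi\|_{C^2}|F|_{L^1_q}.
\]
If $B_n\to B$ and $F_n\to F$ in $L^1_q(\R^3)$, then $\cL_n(F_n;w,\phi)\to\cL(F;w,\phi)$.
\end{prop}
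\begin{proof}
The functions $\beta_w$ and $W$ are continuous and bounded by $|w|_{L^1}$. By \eqref{tay} and \eqref{adm},
\begin{equation}\label{Ab}
|\cA\phi|\le C[B]\|\phi\|_{C^2}(|z|^{-2}+|z|^q).
\end{equation}
We use this for $|v|\le\varrho+1$. For $|v|>\varrho+1$, $\cA\phi$ vanishes in the Landau case and is estimated by \eqref{long} in the Boltzmann case. Thus
\[
\int|\cA\phi|\dd v\le C_\varrho[B]\|\phi\|_{C^2}\langle v_*\rangle^q .
\]
The measure $S$ has mass $4\pi\kappa$ in the unit ball and is bounded by $C[B]|z|^q$ outside it. So $\int_{U_\varrho}|S*g|\dd v\le C_\varrho[B]|g|_{L^1_q}$. These two bounds prove the estimate.

They also allow us to replace $F_{n*}$ by $F_*$ and $S_n*F_n$ by $S_n*F$ in $\cL_n$, with an error that tends to zero. The integrands in \eqref{A} and \eqref{S} are continuous in $(\gamma,\ep)$, and $m_n\rightharpoonup m$. Hence $\cA_n\phi\to\cA\phi$ for $z\ne0$, and $S_n\rightharpoonup S$ locally as measures.

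For fixed $v_*$, the functions $\cA_n\phi$ are supported in a fixed ball, because $|z|\le\sqrt2|v'-v_*|$. By \eqref{Ab} they converge in $L^1(\dd v)$. Also $S_n*F\to S*F$ in $L^1(U_\varrho)$, first for $F\in C_c$ and then in general by density. Since $\beta_w(F_n)$ and $W(F_n)$ converge boundedly in measure, dominated convergence completes the proof.
\end{proof}

\end{document}
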